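\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\HH}{HH}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\HB}{\mathsf{H}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Polynomial identities in cohomology]{On polynomial identities in the cohomology of a finite tensor category}
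\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C$ be a finite tensor category over an algebraically closed field of any characteristic. We prove that the Ext algebra of every object of $\C$, or of an exact $\C$-module category, satisfies a polynomial identity. This property is predicted by the finite generation conjecture of Etingof and Ostrik. The identity is obtained by counting morphisms in the Drinfeld center of $\C$. We deduce finite generation of cohomology for blocks of Loewy length at most three, for blocks that are quantum complete intersections, and for Koszul blocks with Noetherian Koszul dual.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite tensor category $\C$. Etingof and Ostrik conjectured in \cite{EO} that the algebra $\Ext_\C^*(\be,\be)$ is finitely generated and that $\Ext^*_\C(\be,X)$ is a finitely generated module over it for every object $X$. The conjecture is known for finite group schemes \cite{FS} and their Drinfeld doubles \cite{N}, and for large families of small quantum groups and pointed Hopf algebras \cite{GK, MPSW, AAPW}. Its behavior under duality and passage to the center was studied in \cite{NP}.

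Bergh \cite{B} recently showed that the conjecture is equivalent to a finiteness condition on the Hochschild cohomology of the algebra underlying $\C$. This condition, denoted (Fg), can be checked on each block separately. It fails for many self-injective algebras, and a common reason is that their Ext algebras are too far from being commutative. For example, the Ext algebra of the simple module over
\begin{equation}
\label{quantum exterior}
k\langle x,y\rangle/(x^2,\; y^2,\; xy+qyx)
\end{equation}
is a quantum plane, and (Fg) fails unless $q$ is a root of unity \cite{BGMS, BO}. Further examples of this kind appear in the work of Erdmann and Solberg \cite{ES}. The ring $\Ext^*_\C(\be,\be)$ is graded commutative, but this fact concerns one object and so only one block.

The conjecture implies that for every object $M$ the algebra $\Ext_\C^*(M,M)$ is a finite module over its center. In particular, this algebra should satisfy a polynomial identity. Our main result establishes this consequence with no assumptions on $\C$ or on the characteristic (Theorem~\ref{PI theorem}). It also holds for bounded complexes in exact module categories, and the degree of the identity is explicit. For a module $M$ over a finite dimensional Hopf algebra $H$ there is an identity of degree
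\[
11\,\dim(H)\,\dim(M)^2.
\]

For some classes of algebras the absence of a polynomial identity is the only obstruction to (Fg). We thus obtain (Fg) for all blocks of Loewy length at most three, for local Koszul blocks of Loewy length four, for Koszul blocks with Noetherian Koszul dual, and for blocks that are quantum complete intersections (Theorem~\ref{main thm}). Nothing is assumed here about the other blocks of the category. For example, if $q$ is not a root of unity then \eqref{quantum exterior} is not derived equivalent to a block of any finite dimensional Hopf algebra.

These results fall short of the Etingof--Ostrik conjecture. We prove finite generation only for the blocks listed above, and the whole conjecture only for categories whose principal block is one of them (Corollary~\ref{main cor}).

The argument goes as follows. We identify $\Ext^*(M,M)$ with the cohomology of the Drinfeld center $\Z(\C)$ with coefficients in an algebra $A$. Using the braiding, one obtains all $n!$ products of $n$ cohomology classes from a single class with coefficients in $A^{\ot n}$, by applying morphisms $A^{\ot n}\to A$. The dimension of the space of such morphisms grows at most exponentially in $n$. For large $n$ this forces a linear relation between the $n!$ products, with coefficients independent of the classes.

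Comparing $n!$ with an exponential bound in order to produce an identity is Regev's method \cite{Re}. Etingof and Penneys \cite{EP} used such a comparison in braided categories to prove rigidity. The commutativity property in Lemma~\ref{commutativity} is standard; cf.\ \cite{MPSW}.

We proceed in the following order.

Section 2 collects the facts we need about tensor categories, polynomial identities, and condition (Fg).

In Section 3 we construct an identity for the cohomology of an algebra in a braided finite tensor category.

In Section 4 we apply this construction to Ext algebras in exact module categories.

In Section 5 we prove finite generation for the blocks listed above.

\section{Preliminaries}

\subsection{General conventions}

The ground field $k$ is algebraically closed, of arbitrary characteristic. Categories and functors are $k$-linear. A ring is called Noetherian if it is so on both sides. Our references for finite tensor categories and their module categories are \cite{EO, EGNO}.

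Complexes are graded cohomologically, and $\Hom^\bullet$ denotes the complex of homogeneous maps. The degree of a homogeneous element $x$ is $|x|$. Tensor products of complexes and of homogeneous maps are formed with the Koszul sign rule. For a bounded complex $M$ in an abelian category $\M$ we put
\[
\Ext_\M^*(M,M)=\bigoplus_{n\in\mathbb{Z}}\Hom_{D^b(\M)}(M,M[n]).
\]
This is a graded algebra under composition.

\subsection{Finite tensor categories and their centers}
\label{tensor section}

In a finite tensor category $\C$ the tensor product is exact, and the product of a projective object with any object is projective. The Frobenius--Perron dimension is additive and multiplicative, and it is at least $1$ on every simple object. Since the dimension of $\Hom_\C(X,Y)$ is at most the product of the lengths of $X$ and $Y$, we have
\begin{equation}
\label{Hom bound}
\dim\Hom_\C(X,Y)\leq \FPdim(X)\FPdim(Y).
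\end{equation}
For a bounded complex $Y$ in $\C$ we write
\[
\|Y\|=\sum_i\FPdim(Y^i).
\]

The Drinfeld center $\Z(\C)$ is a braided finite tensor category of dimension $\FPdim(\C)^2$ \cite[Theorem 7.16.6]{EGNO}. The forgetful functor $F:\Z(\C)\to\C$ is surjective, and therefore it takes projective objects to projective objects \cite[Corollary 7.13.11, Theorem 6.1.16]{EGNO}. By \cite[Lemma 6.2.4]{EGNO}, its right adjoint $I$ satisfies
\begin{equation}
\label{dimension of I}
\FPdim(I(X))=\FPdim(\C)\FPdim(X).
\end{equation}

A finite left $\C$-module category $\M$ is {\em exact} if $P\ot M$ is projective for all projective $P\in\C$ and all $M\in \M$. The regular module category $\C$ is exact. Projective and injective objects of an exact module category coincide \cite{EO}.

\begin{definition}
A {\em block} of $\M$ is an indecomposable basic algebra $\Lambda$ such that $\Rep(\Lambda)$ is equivalent to a direct summand of the abelian category $\M$. The {\em principal block} of $\C$ is the one corresponding to the summand that contains $\be$.
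\end{definition}

Thus blocks of exact module categories are self-injective.

\subsection{Polynomial identities}

We say that an algebra $E$ satisfies a {\em multilinear identity of degree $n$} if there are scalars $a_\sigma$, $\sigma\in S_n$, not all zero, such that
\begin{equation}
\label{identity}
\sum_{\sigma\in S_n}a_\sigma\, x_{\sigma(1)}\cdots x_{\sigma(n)}=0
\qquad\text{for all } x_1,\dots,x_n\in E.
\end{equation}
In this case $E$ is called a {\em PI algebra}. Subalgebras and quotients inherit the identity. The following classical results can be found in \cite[Chapter 13]{MR} and \cite[Chapter 10]{KL}.

\begin{proposition}
\label{PI facts}
Let $E$ be a finitely generated PI algebra over $k$.
\begin{enumerate}
\item[(i)] The Gelfand--Kirillov dimension of $E$ is finite.
\item[(ii)] Simple $E$-modules are finite dimensional.
\item[(iii)] If $E$ is integral over its center $Z$, then $E$ is a finite $Z$-module and $Z$ is a finitely generated algebra.
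\end{enumerate}
\end{proposition}

Part (iii) combines Shirshov's theorem with the Artin--Tate lemma.

\begin{example}
\label{quantum plane}
Let $t\in k^\times$, and suppose that the quantum plane $k\langle z,w\rangle/(wz-tzw)$ satisfies a multilinear identity of degree $n$. We claim that $t$ is a root of unity of order at most $n/2$.

Let $z$ and $w$ act on a space with basis $\{v_i\}$ by $zv_i=v_{i+1}$ and $wv_i=t^iv_i$. If $t$ has infinite order, take $i\in\mathbb{Z}$. If $t$ has order $m$, take $i\in\mathbb{Z}/m\mathbb{Z}$. In the first case, consecutive matrix units $v_i\mapsto v_{i+1}$, $0\leq i<n$, are realized on $v_0,\dots,v_n$ by elements $zf_i(w)$, where the $f_i$ are interpolation polynomials. Exactly one ordering of these $n$ elements has a product that does not kill $v_0$, so there is no identity of degree $n$. In the second case the quantum plane maps onto $M_m(k)$, which satisfies no identity of degree less than $2m$.
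\end{example}

\subsection{The finite generation condition}

Let $\Lambda$ be a finite dimensional algebra with radical $J$, and put
\[
E(\Lambda)=\Ext^*_\Lambda(\Lambda/J,\Lambda/J).
\]
Following \cite{EHSST}, we say that $\Lambda$ satisfies (Fg) if $\HH^*(\Lambda)$ is Noetherian and $E(\Lambda)$ is a finite $\HH^*(\Lambda)$-module. In this case $E(\Lambda)$ is Noetherian. Condition (Fg) is invariant under derived equivalences \cite{KPS}.

An algebra $E$ is {\em twisted Calabi--Yau of dimension $d$} if it has a finite resolution by finitely generated projective bimodules, $\Ext^i_{E^e}(E,E^e)=0$ for $i\neq d$, and $\Ext^d_{E^e}(E,E^e)$ is an invertible bimodule. Here $E^e=E\ot E^{\mathrm{op}}$.

We will use the following known results.

\begin{proposition}
\label{known facts}
Let $\Lambda$ be an indecomposable basic self-injective algebra.
\begin{enumerate}
\item[(i)] If $\Lambda$ is not simple and has finite representation type, then it is periodic as a bimodule \cite{Du}. Consequently it satisfies {\em (Fg)}.
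\item[(ii)] If $J^3=0$ and $\Lambda$ has infinite representation type, then $J^2\neq0$ and $\Lambda$ is Koszul \cite{MV}; see also \cite[Section 1]{ES}.
\item[(iii)] If $\Lambda$ is Koszul of Loewy length $d+1$, then $E(\Lambda)$ is twisted Calabi--Yau of dimension $d$ \cite{MV, RR}.
\item[(iv)] If $\Lambda$ is Koszul, the graded center of $E(\Lambda)$ is Noetherian, and $E(\Lambda)$ is a finite module over its graded center, then $\Lambda$ satisfies {\em (Fg)} \cite[Theorem 1.3]{ES}.
\end{enumerate}
\end{proposition}

\begin{proposition}
\label{low dimension}
Let $E$ be a non-negatively graded, locally finite, twisted Calabi--Yau algebra of dimension $d$ whose Gelfand--Kirillov dimension is finite. Then $E$ is Noetherian in each of the following cases:
\begin{enumerate}
\item[(i)] $d=2$ \cite{RR};
\item[(ii)] $d=3$, $E_0=k$, and $E$ is generated in degree one \cite{ATV}.
\end{enumerate}
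\end{proposition}

In case (ii) the hypotheses say that $E$ is Artin--Schelter regular of dimension three, see \cite{RR}.

\begin{example}
\label{qci}
A {\em quantum complete intersection} is an algebra
\[
\Lambda=k\langle x_1,\dots,x_c\rangle/(x_i^{a_i},\; x_ix_j-q_{ij}x_jx_i \text{ for } i<j),
\]
where $a_i\geq 2$ and $q_{ij}\in k^\times$. Bergh and Oppermann computed $E(\Lambda)$ in \cite[Section 5]{BO}. It contains elements $z_1,\dots,z_c$ of degree two such that, for $i<j$, the elements $z_i$ and $z_j$ generate a quantum plane with parameter $q_{ij}^{\pm a_ia_j}$. The sign depends on the order of the two generators. They also proved that $\Lambda$ satisfies (Fg) if and only if all $q_{ij}$ are roots of unity.
\end{example}

\section{Cohomology of algebras in a braided category}

In this section $\B$ is a braided finite tensor category.

\subsection{External products}

Complexes in $\B$ that are bounded above form a braided monoidal category. Its braiding, again denoted by $c$, equals $(-1)^{ij}c_{Y^i,W^j}$ on the summand $Y^i\ot W^j$ of $Y\ot W$.

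Choose a projective resolution $\pi:P\to\be$. For a bounded complex $Y$ let
\[
\HB(Y)=H^*(\Hom^\bullet_\B(P,Y))=\bigoplus_n\Hom_{D^b(\B)}(\be,Y[n]).
\]
A chain map $f:Y\to W$ induces a map $\HB(f):\HB(Y)\to\HB(W)$, which depends linearly on $f$.

For $n\geq 1$ the map $\pi^{\ot n}:P^{\ot n}\to\be$ is also a projective resolution. Hence there is a chain map $\Delta_n:P\to P^{\ot n}$ with $\pi^{\ot n}\circ\Delta_n=\pi$, and it is unique up to homotopy. For homogeneous cocycles $x_i\in\Hom_\B^\bullet(P,Y_i)$ define
\[
x_1\times\cdots\times x_n=[(x_1\ot\cdots\ot x_n)\circ\Delta_n]\in \HB(Y_1\ot\cdots\ot Y_n).
\]
This class depends only on the classes of the $x_i$ and is natural in the $Y_i$. The operation $\times$ is associative by uniqueness of $\Delta_n$.

\begin{lemma}
\label{commutativity}
For homogeneous $x\in\HB(Y)$ and $y\in\HB(W)$ one has
\[
\HB(c_{Y,W})(x\times y)=(-1)^{|x||y|}\,y\times x.
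\]
\end{lemma}
\begin{proof}
Represent $x$ and $y$ by cocycles. Naturality of the braiding gives
\[
c_{Y,W}\circ(x\ot y)=(-1)^{|x||y|}(y\ot x)\circ c_{P,P}.
\]
It also gives $(\pi\ot\pi)\circ c_{P,P}=\pi\ot\pi$, because $c_{\be,\be}$ is the identity. Therefore $c_{P,P}\circ\Delta_2$ is homotopic to $\Delta_2$. Composing the displayed equality with $\Delta_2$ proves the lemma.
\end{proof}

\begin{corollary}
\label{permutations}
Let $Y$ be a bounded complex and let $\sigma\in S_n$. There are a chain automorphism $\beta_\sigma$ of $Y^{\ot n}$ and signs $\eps(\sigma,\mathbf{p})$, $\mathbf{p}\in(\mathbb{Z}/2\mathbb{Z})^n$, such that
\[
x_{\sigma(1)}\times\cdots\times x_{\sigma(n)}
=\eps(\sigma,\mathbf{p})\,\HB(\beta_\sigma)(x_1\times\cdots\times x_n)
\]
for all homogeneous $x_1,\dots,x_n\in\HB(Y)$ whose degrees reduce to $\mathbf{p}$ modulo $2$.
\end{corollary}
\begin{proof}
Choose a sequence of transpositions of adjacent positions that transforms the word $1,\dots,n$ into $\sigma(1),\dots,\sigma(n)$. Let $\beta_\sigma$ be the composition of the corresponding maps $\id\ot c_{Y,Y}\ot\id$. By Lemma~\ref{commutativity}, together with naturality and associativity of $\times$, each of these maps interchanges two adjacent factors of an external product. It also introduces a sign, which depends only on the parities of these two factors.
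\end{proof}

\subsection{Construction of an identity}

Let $A$ be a nonzero bounded complex in $\B$ with an associative unital multiplication $\mu:A\ot A\to A$, where the multiplication and the unit are chain maps. Then $\HB(A)$ is a graded algebra with product $xy=\HB(\mu)(x\times y)$. Let $\mu_n:A^{\ot n}\to A$ be the iterated multiplication.

\begin{proposition}
\label{braided PI}
For every integer $n\geq 11\|A\|$ the algebra $\HB(A)$ satisfies a multilinear identity of degree $n$.
\end{proposition}
\begin{proof}
Put $D=\|A\|\geq 1$, and let $V_n$ be the space of chain maps $A^{\ot n}\to A$. A chain map is determined by the morphism it induces between the direct sums of all terms. Since $\|A^{\ot n}\|=D^n$, inequality \eqref{Hom bound} gives
\[
\dim V_n\leq D^{n+1}.
\]
Consider the linear map
\[
k^{S_n}\to\bigoplus_{\mathbf{p}\in(\mathbb{Z}/2\mathbb{Z})^n}V_n,
\qquad
(a_\sigma)\mapsto\Big(\sum_\sigma a_\sigma\,\eps(\sigma,\mathbf{p})\,\mu_n\circ\beta_\sigma\Big)_{\mathbf{p}}.
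\]
Its target has dimension at most $2^nD^{n+1}$. We have $11>4e$ and $2^n\geq n\geq D$, so
\[
n!>(n/e)^n>(4D)^n\geq 2^nD^{n+1}.
\]
Hence the kernel contains a nonzero vector $(a_\sigma)$.

Let $x_1,\dots,x_n\in\HB(A)$ be homogeneous, with parity vector $\mathbf{p}$. By Corollary~\ref{permutations},
\[
\sum_\sigma a_\sigma\, x_{\sigma(1)}\cdots x_{\sigma(n)}
=\HB\Big(\sum_\sigma a_\sigma\,\eps(\sigma,\mathbf{p})\,\mu_n\circ\beta_\sigma\Big)(x_1\times\cdots\times x_n)=0.
\]
The coefficients $a_\sigma$ do not depend on $\mathbf{p}$. Therefore \eqref{identity} holds for all elements of $\HB(A)$ by multilinearity.
\end{proof}

\section{Ext algebras in exact module categories}

Now let $\C$ be an arbitrary finite tensor category and let $\M$ be an exact left $\C$-module category. We apply Section 3 to $\B=\Z(\C)$.

\subsection{The endomorphism algebra in the center}

The category $\B$ acts on $\M$ through $F$. We abbreviate $F(Y)\ot M$ to $Y\ot M$. By Section~\ref{tensor section}, the object $Y\ot M$ is projective whenever $Y$ is projective in $\B$.

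For objects $M,N\in\M$ let $[M,N]\in\B$ be their internal Hom with respect to this action, so that
\begin{equation}
\label{internal Hom}
\Hom_\B(Y,[M,N])\cong\Hom_\M(Y\ot M,N),\qquad Y\in\B.
\end{equation}

Let $M$ be a nonzero bounded complex in $\M$. Denote by $A_M$ the internal Hom complex of $M$ with itself. Its terms are
\[
A_M^n=\bigoplus_i\,[M^i,M^{i+n}].
\]
The counits of \eqref{internal Hom} give a chain map $\ev:A_M\ot M\to M$. For every complex $Y$ in $\B$ that is bounded above, we obtain an isomorphism of complexes
\begin{equation}
\label{adjunction}
\Hom^\bullet_\B(Y,A_M)\xrightarrow{\ \sim\ }\Hom_\M^\bullet(Y\ot M,M),
\qquad x\mapsto\widehat{x}=\ev\circ(x\ot\id_M).
\end{equation}
The complex $A_M$ is an associative algebra. Its unit corresponds to $\id_M$, and its multiplication is determined by
\begin{equation}
\label{multiplication}
\ev\circ(\mu\ot\id_M)=\ev\circ(\id_{A_M}\ot\ev).
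\end{equation}

\begin{proposition}
\label{Ext as cohomology}
There is an isomorphism of graded algebras
\[
\HB(A_M)\cong\Ext^*_\M(M,M).
\]
\end{proposition}
\begin{proof}
The complex $P\ot M$ is bounded above and has projective terms. The map $\pi\ot\id_M:P\ot M\to M$ is a quasi-isomorphism, since the action is exact in each variable. Thus \eqref{adjunction} with $Y=P$ induces an isomorphism of graded spaces $\HB(A_M)\to\Ext^*_\M(M,M)$.

It remains to compare the products. Let $x,y\in\Hom_\B^\bullet(P,A_M)$ be homogeneous cocycles. The map $\id_P\ot\widehat{y}:P\ot P\ot M\to P\ot M$ satisfies
\[
(\pi\ot\id_M)\circ(\id_P\ot\widehat{y})=\widehat{y}\circ(\pi\ot\id_{P\ot M}).
\]
So it is a lift of the class of $\widehat y$ to a map between two projective resolutions of $M$. The composition of the classes of $\widehat{x}$ and $\widehat{y}$ is therefore represented on $P\ot P\ot M$ by
\begin{align*}
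\widehat{x}\circ(\id_P\ot\widehat{y})
&=\ev\circ(\id_{A_M}\ot\ev)\circ(x\ot y\ot\id_M)\\
&=\ev\circ\big((\mu\circ(x\ot y))\ot\id_M\big),
\end{align*}
where we used \eqref{multiplication}. Precomposing with $\Delta_2\ot\id_M$ gives the image of $\mu\circ(x\ot y)\circ\Delta_2$ under \eqref{adjunction}. The latter cocycle represents the product $xy$ in $\HB(A_M)$.
\end{proof}

\subsection{The polynomial identity}

\begin{theorem}
\label{PI theorem}
Let $\C$ be a finite tensor category, let $\M$ be an exact $\C$-module category, and let $M$ be a nonzero bounded complex in $\M$. Then $\Ext^*_\M(M,M)$ is a PI algebra. If $\M=\C$, it satisfies a multilinear identity of every degree
\[
n\geq 11\,\FPdim(\C)\,\|M\|^2.
\]
\end{theorem}
\begin{proof}
The first statement follows from Propositions~\ref{braided PI} and \ref{Ext as cohomology}. Suppose that $\M=\C$. For objects $X,X'\in\C$ and $Y\in\B$ we have
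\[
\Hom_\C(F(Y)\ot X,X')\cong\Hom_\C(F(Y),X'\ot X^*)\cong\Hom_\B(Y,I(X'\ot X^*)).
\]
Thus $[X,X']\cong I(X'\ot X^*)$. Now \eqref{dimension of I} gives $\|A_M\|=\FPdim(\C)\,\|M\|^2$.
\end{proof}

\begin{corollary}
\label{blocks are PI}
Let $\Lambda$ be a finite dimensional algebra that is derived equivalent to a block of an exact module category over a finite tensor category. Then $E(\Lambda)$ is a PI algebra.
\end{corollary}
\begin{proof}
Let $\M$ be the module category. The derived category of a block is a direct summand of $D^b(\M)$. So $E(\Lambda)\cong\Ext_\M^*(M,M)$, where $M$ is the complex corresponding to $\Lambda/J$.
\end{proof}

\section{Finite generation of cohomology of blocks}

\subsection{Koszul algebras with a polynomial identity}

We will use the following theorem of Stafford and Zhang \cite{SZ}. Let $E$ be a Noetherian PI ring of finite global dimension, and suppose that the projective dimension of $E/\mathfrak{m}$ is the same for all maximal two-sided ideals $\mathfrak{m}$. Then $E$ is integral over its center.

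\begin{proposition}
\label{Koszul criterion}
Let $\Lambda$ be an indecomposable basic self-injective Koszul algebra. If $E(\Lambda)$ is a Noetherian PI algebra, then $\Lambda$ satisfies {\em (Fg)}.
\end{proposition}
\begin{proof}
The algebra $E=E(\Lambda)$ is generated in degrees $0$ and $1$, so it is finitely generated. By Proposition~\ref{known facts}(iii), it is twisted Calabi--Yau of some dimension $d$. Hence $E$ has a resolution of length $d$ by finitely generated projective bimodules, and its global dimension is at most $d$.

Let $U=\Ext^d_{E^e}(E,E^e)$. For every bimodule $N$ the resolution gives
\[
\Ext^d_{E^e}(E,N)\cong U\ot_{E^e}N.
\]
Let $V$ be a nonzero finite dimensional left $E$-module. Then $\Hom_k(V,E)=E\ot V^*$, so
\[
\Ext^d_E(V,E)\cong\Ext^d_{E^e}(E,\Hom_k(V,E))\cong V^*\ot_E U.
\]
This space is nonzero because $U$ is invertible. Thus $V$ has projective dimension exactly $d$. The same argument applies to right modules. By Proposition~\ref{PI facts}(ii), the quotient $E/\mathfrak{m}$ is finite dimensional for every maximal ideal $\mathfrak{m}$. The theorem of Stafford and Zhang now shows that $E$ is integral over its center $Z$.

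By Proposition~\ref{PI facts}(iii), $E$ is a finite $Z$-module and $Z$ is finitely generated. The center of a $\mathbb{Z}$-graded algebra is graded, so we can choose finitely many homogeneous generators of $Z$. Their squares generate a Noetherian subalgebra $Z'$ over which $E$ is finite.

The elements of $Z'$ are central and have only even degree components. Hence $Z'$ lies in the graded center of $E$. The graded center is then a $Z'$-submodule of $E$, so it is finite over $Z'$ and is Noetherian. Also, $E$ is finite over it. The result follows from Proposition~\ref{known facts}(iv).
\end{proof}

\subsection{Blocks satisfying (Fg)}

\begin{theorem}
\label{main thm}
Let $\Gamma$ be a block of an exact module category over a finite tensor category. Suppose that $\Gamma$ is derived equivalent to a basic self-injective algebra $\Lambda$, with radical $J$, of one of the following types:
\begin{enumerate}
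\item[(i)] $\Lambda$ is Koszul and $E(\Lambda)$ is Noetherian;
\item[(ii)] $J^3=0$;
\item[(iii)] $\Lambda$ is local and Koszul, and $J^4=0$;
\item[(iv)] $\Lambda$ is a quantum complete intersection.
\end{enumerate}
Then $\Gamma$ satisfies {\em (Fg)}. In case {\em (iv)} all the parameters $q_{ij}$ are roots of unity.
\end{theorem}
\begin{proof}
Derived equivalences preserve indecomposability and (Fg). So $\Lambda$ is indecomposable, and it suffices to prove (Fg) for $\Lambda$. By Corollary~\ref{blocks are PI}, the algebra $E=E(\Lambda)$ is PI.

(i) This is Proposition~\ref{Koszul criterion}.

(ii) If $\Lambda$ is simple there is nothing to prove. If it has finite representation type, use Proposition~\ref{known facts}(i). Otherwise $\Lambda$ is Koszul and $E$ is twisted Calabi--Yau of dimension two, by Proposition~\ref{known facts}(ii) and (iii). The algebra $E$ is finitely generated and PI, so its Gelfand--Kirillov dimension is finite by Proposition~\ref{PI facts}(i). It is Noetherian by Proposition~\ref{low dimension}(i). Thus case (i) applies.

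(iii) By (ii) we may assume that $J^3\neq0$. Then $E$ is connected, generated in degree one, and twisted Calabi--Yau of dimension three. As above, its Gelfand--Kirillov dimension is finite. It is Noetherian by Proposition~\ref{low dimension}(ii), and case (i) applies again.

(iv) The quantum planes of Example~\ref{qci} are subalgebras of $E$, so they are PI. By Example~\ref{quantum plane}, each $q_{ij}^{a_ia_j}$ is a root of unity. Hence so is each $q_{ij}$, and $\Lambda$ satisfies (Fg) by the theorem of Bergh and Oppermann recalled in Example~\ref{qci}.
\end{proof}

\begin{remark}
The parameters in case (iv) can be bounded. Suppose that a quantum complete intersection is a block of $\Rep(H)$, where $H$ is a finite dimensional Hopf algebra. Let $S$ be the simple $H$-module in this block. Theorem~\ref{PI theorem} and Example~\ref{quantum plane} show that the order of $q_{ij}^{a_ia_j}$ is at most $\frac{11}{2}\dim(H)\dim(S)^2$. Both $\dim(S)^2$ and $a_1\cdots a_c$ are at most $\dim(H)$. Therefore, over a given field $k$, only finitely many quantum complete intersections are blocks of Hopf algebras of a given dimension.
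\end{remark}

\begin{corollary}
Let $\Gamma$ be as in Theorem~\ref{main thm}, and let $M$ be a finite dimensional $\Gamma$-module with $\Ext^n_\Gamma(M,M)=0$ for all large $n$. Then $M$ is projective. In particular, the Auslander--Reiten conjecture holds for $\Gamma$.
\end{corollary}
\begin{proof}
The hypothesis implies that the support variety of $M$ is trivial. Over a self-injective algebra satisfying (Fg), a module with trivial support variety is projective \cite{EHSST}.
\end{proof}

\begin{corollary}
\label{main cor}
Let $\C$ be a finite tensor category whose principal block satisfies the hypothesis of Theorem~\ref{main thm}. Then the Etingof--Ostrik conjecture holds for $\C$.
\end{corollary}
\begin{proof}
Let $S$ be the direct sum of the simple objects of the principal block, and put $E=\Ext^*_\C(S,S)$. This algebra is Noetherian by Theorem~\ref{main thm}. Let $e\in E$ be the projection onto the summand $\be$. Then $R=\Ext^*_\C(\be,\be)$ equals $eEe$, and $\Ext_\C^*(\be,S)=Ee$.

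A right $R$-submodule $N\subset Ee$ generates a right ideal $NE$ of $E$, and $NEe=N$. Hence $Ee$ is a Noetherian $R$-module. In particular its summand $R$ is Noetherian. Since $R$ is connected and graded commutative, it is a finitely generated algebra.

For a simple object $X$, the module $\Ext^*_\C(\be,X)$ is a summand of $Ee$ if $X$ lies in the principal block, and it is zero otherwise. Finite generation for arbitrary $X$ follows from long exact sequences, by induction on the length of $X$.
\end{proof}

\end{document}
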